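\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\mZ}{\mathbb{Z}}
\newcommand{\mS}{\mathbb{S}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Si}{\Sigma}
\newcommand{\La}{\Lambda}
\newcommand{\om}{\omega}
\newcommand{\de}{\delta}
\newcommand{\ga}{\gamma}
\newcommand{\ep}{\epsilon}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\ind}{\operatorname{index}}
\newcommand{\nul}{\operatorname{nul}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\spt}{\operatorname{spt}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\theoremstyle{definition}
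\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\begin{document}

\title[Codimension of higher multiplicity]{On the codimension of higher multiplicity in min-max theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how degenerate a metric on a closed manifold $M^{n+1}$, $3\leq n+1\leq 7$, has to be before it can force higher multiplicity in the volume spectrum. For an arbitrary metric, each width is realized by a minimal hypersurface that is two-sided with multiplicity one, except along degenerate stable components that are non-isolated or are local maxima of area of order at least $n$. This order is sharp.

It follows that, when $M$ has no one-sided hypersurfaces, multiplicity one holds for every member of a generic family of metrics with fewer than $2$ parameters in dimensions $3,4,5$, and with fewer than $4$ parameters in dimensions $6,7$. These numbers are optimal, and for general $M$ the optimal numbers are $1$ and $2$.
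\end{abstract}

\maketitle

\section{Introduction}

Let $(M^{n+1},g)$ be a closed connected Riemannian manifold with $3\leq n+1\leq 7$, and let $\{\om_k(M,g)\}_{k\in\N}$ be its volume spectrum \cite{Gromov,Guth,MN17}. By the min-max theory of Almgren, Pitts, Schoen-Simon and Marques-Neves \cite{MN16}, there are disjoint, connected, closed, embedded minimal hypersurfaces $\Si_i$ and positive integers $m_i$ such that
\begin{equation}\label{E:realization}
\om_k(M,g)=\sum_{i=1}^l m_i\Area(\Si_i),\qquad \sum_{i=1}^l\ind(\Si_i)\leq k.
\end{equation}
When $g$ is bumpy, Zhou \cite{Zhou} proved that one can take all $\Si_i$ two-sided and all $m_i=1$, and Marques-Neves \cite{MN21} showed that the total index is then $k$. For the Allen-Cahn analogue see \cite{CM,LLW}. Bumpiness cannot simply be dropped. Wang-Zhou \cite{WZ} found metrics on $\mS^{n+1}$ for which $\om_2$ is realized only with multiplicity two, by a sphere at which area has a local maximum of order $2n$.

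This leaves open which degeneracies can force multiplicity, and what codimension they have in the space of metrics. The second question matters as soon as the Morse theory of area \cite{MN21,MMN} is used along a path of metrics, because a generic path need not stay bumpy. We answer both questions.

Given a connected, closed, embedded minimal hypersurface $S$, let $\hat S$ be $S$ if it is two-sided, and its two-sided double cover otherwise. We call $S$ {\em degenerate stable} if the first eigenvalue of the Jacobi operator of $\hat S$ is zero. In this case $\hat S$ is the leaf $S_0$ of a canonical local foliation $\{S_t\}$ by hypersurfaces of constant mean curvature; see Lemma \ref{L:foliation}. Put $a(t)=\Area(S_t)$. The {\em order} of $S$ is the order of vanishing of $a(t)-a(0)$ at $t=0$; it lies in $\{3,4,\dots,\infty\}$.

\begin{definition}
A degenerate stable $S$ is {\em exceptional} if either $t=0$ is a non-isolated critical point of $a$, or $t=0$ is a strict local maximum of $a$ and the order of $S$ is at least $n$.
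\end{definition}

\begin{theoremA}
Let $g$ be an arbitrary smooth metric on $M^{n+1}$, $3\leq n+1\leq 7$, and let $k\in\N$. Then \eqref{E:realization} can be achieved so that every $\Si_i$ which is not exceptional is two-sided and has $m_i=1$.

In particular, if $(M,g)$ contains no exceptional hypersurface, there is a closed, embedded, two-sided minimal hypersurface $\Si$, possibly disconnected, with
\begin{equation}\label{E:mult one}
\Area(\Si)=\om_k(M,g),\qquad \ind(\Si)\leq k\leq \ind(\Si)+\nul(\Si).
\end{equation}
\end{theoremA}

A local maximum of finite order has even order. So every exceptional hypersurface has order at least $q_n$, where
\[ q_n=4\ \text{ for } n=2,3,4,\qquad q_n=6\ \text{ for } n=5,6. \]

\begin{theoremB}
Let $P$ be a compact manifold of dimension $p$, possibly with boundary. Assume that
\begin{enumerate}[label=(\alph*)]
\item $p<q_n-2$ and $H_n(M,\mZ_2)=0$, or
\item $p<(q_n-2)/2$.
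\end{enumerate}
Then for a $C^\infty$-generic family $\{\ga(\tau)\}_{\tau\in P}$ of metrics on $M$, conclusion \eqref{E:mult one} holds for every $\tau\in P$ and every $k\in\N$. The same is true among families with prescribed bumpy values on $\partial P$.
\end{theoremB}

For instance, any two bumpy metrics on a mod $2$ homology sphere are joined by a path along which multiplicity one never fails. Our last result shows that the order in Theorem A and both bounds in Theorem B are optimal. We write $\sigma_n$ for the area of the unit sphere $\mS^n$.

\begin{theoremC}
Let $2\leq n\leq 6$, $m\in\N$, and let $q\geq q_n$ be even.
\begin{enumerate}[label=(\alph*)]
\item There is a family of metrics on $\mS^{n+1}$, parametrized by a closed ball of dimension $q-2$, such that every $C^\infty$-nearby family contains a metric $g'$ with the following property. The only connected, closed, embedded minimal hypersurface of area at most $(m+1)\sigma_n$ is a sphere $S'$, which is a local maximum of order $q$, and
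\[ \om_m(\mS^{n+1},g')=m\Area(S'). \]
\item The same holds on $\RP^{n+1}$ for a family with $(q-2)/2$ parameters, where now $S'$ is a one-sided $\RP^n$ and $\om_m(\RP^{n+1},g')=2m\Area(S')$.
\end{enumerate}
\end{theoremC}

\begin{remark}
Theorem C improves the examples of \cite{WZ} in three ways. The order $2n$ is lowered to the optimal value $q_n$, the multiplicity can be arbitrarily large, and the examples cannot be removed by perturbing the family. Together, Theorems A and C show that a quartic maximum of area can force multiplicity in dimensions $3,4,5$, but never in dimensions $6,7$.
\end{remark}

\begin{remark}
Theorem A gives a necessary condition. We do not decide whether a given exceptional hypersurface appears in a given width, and we prove nothing for $n+1\geq 8$.
\end{remark}

\subsection{Sketch of the proof}
We use the main theorem of \cite{Zhou}, and our argument resembles its proof in one respect. Area is replaced by a nearby functional whose critical points have prescribed mean curvature, and the perturbation is chosen so that the equation satisfied by the heights of collapsing sheets has no solution. In \cite{Zhou} the perturbation is $-\ep\int_\Omega h$, and $h$ is chosen so that the unique solution of $L_S\varphi=2h$ changes sign. This choice is impossible when $S$ is degenerate stable, since one can add to any solution a large multiple of the positive Jacobi field. The obstruction therefore has to come from the cokernel of $L_S$, that is, from the total force acting on one sheet.

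The term $\int_\Omega h$ pushes adjacent sheets in opposite directions, so it cannot give this force a definite sign. We use instead the functional $\int_\Si e^{nsf}$ with $s\to0$. Its critical points have mean curvature $-ns\,\partial_\nu f$, and we choose $f$ near each $S$ so that the new force has the same sign as $a'(t)$. At an inflection point or a local minimum of $a$, this already prevents collapse. At a local maximum of order $q$, a sheet at height $d$ is pushed away from $S$ by a force of size at least $d^{q-1}$, and only necks can hold it back. The index bound confines the necks to at most $k$ balls of radius comparable to $d$, and these transmit a force of at most $Cd^{n-1}$. Hence collapse is impossible when $q<n$.

Theorem B follows by counting the conditions on the Taylor expansion of $a$. For Theorem C we reverse the comparison: a connected minimal hypersurface of height $d$ has a definite amount of tilt, more than a very flat maximum can sustain.

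The competition between pushing sheets apart and opening a neck comes from the catenoid estimate of Ketover-Marques-Neves \cite{KMN} and its reversal in \cite{WZ}. The foliation and the three types of isolated degenerate hypersurfaces appear in Song \cite{Song}, and perturbing away hypersurfaces along which area is monotone is an idea of Stevens-Sun \cite{StSun}.

\subsection{Outline of the paper}
Section \ref{S:foliation} describes the foliation and the equation for the height function. Section \ref{S:limits} recalls the results we use from min-max theory. Theorems A, B and C are proved in Sections \ref{S:main}, \ref{S:families} and \ref{S:examples}. The appendix contains an isoperimetric estimate in long cylinders.

\section{The foliation near a degenerate stable hypersurface}\label{S:foliation}

\subsection*{Notations}
The mean curvature of a hypersurface with unit normal $\nu$ is $\Div\nu$. Its linearization is the Jacobi operator $L=-\Delta-|A|^2-Ric(\nu,\nu)$. The symbol $\nabla$ denotes the gradient along the hypersurface over which we integrate. When $S$ is one-sided, we work in the double cover of a tubular neighborhood of $S$, and we lift metrics, functions and hypersurfaces to it.

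Throughout this section $S$ is degenerate stable for $g$, and $\varphi_0>0$ spans the kernel of $L$ on $\hat S$. The following construction is standard; compare \cite{BBN,Song}.

\begin{lemma}\label{L:foliation}
For $g'$ near $g$ and $|t|$ small, there is a unique $C^{2,\alpha}$-small function $u$ on $\hat S$ with $\int u\varphi_0=t$ whose normal graph $S_t$ has constant $g'$-mean curvature. Denote this constant by $H_{g'}(t)$. The graphs depend smoothly on $t$ and on parameters in $g'$, and they foliate a neighborhood of $\hat S$. If $S$ is one-sided, the deck transformation maps $S_t$ to $S_{-t}$, and $H_{g'}$ is odd.
\end{lemma}

\begin{proof}
The linear map $(v,c)\mapsto (Lv-c,\int v\varphi_0)$ is an isomorphism from $C^{2,\alpha}\times\R$ to $C^{0,\alpha}\times\R$, so the implicit function theorem applies. At $(g,0)$ the derivative $\partial_tu$ is a positive multiple of $\varphi_0$, so the graphs foliate. The last statement follows from uniqueness.
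\end{proof}

By uniqueness, every small $g'$-minimal graph over $\hat S$ is a leaf. If it is degenerate stable, then its own foliation is the same one up to reparametrization.

Write $H=H_g$, and view $t$ as a function near $\hat S$. Let $\pi$ be the projection onto $\hat S$ along the curves orthogonal to the leaves. In the coordinates $(x,t)=(\pi,t)$,
\[ g=\varphi^2dt^2+g_t,\qquad \varphi>0,\qquad \tfrac12\tr\partial_tg_t=\varphi H(t). \]
On $\hat S$ the function $\varphi$ is a multiple of $\varphi_0$. Since $a'(t)=H(t)\int_{S_t}\varphi$, the hypersurface $S$ has order at least $q$ exactly when $H^{(j)}(0)=0$ for $0\leq j\leq q-2$.

\begin{lemma}\label{L:variation}
Let $j\geq1$, with $j$ even if $S$ is one-sided, and let $f\in C^\infty(M)$ be equal to $t^j$ near $S$. Then
\[ \frac{d}{ds}\Big|_{s=0}H_{e^{2sf}g}(t)=c_jt^{j-1}+O(t^j),\qquad c_j>0. \]
\end{lemma}

\begin{proof}
Let $\dot H(t)$ be the left hand side, and let $v_t$ be the normal velocity of $S_t$ as $s$ varies. Then
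\[ L_{S_t}v_t-\dot H(t)=-n\,\partial_\nu f+fH(t)=-njt^{j-1}/\varphi+O(t^j), \]
and $v_t$ satisfies the linearized constraint. For small $t$ this system is uniformly invertible. Hence $(v_t,\dot H)=t^{j-1}(v,c_j)+O(t^j)$, where $Lv-c_j=-nj/\varphi$ on $\hat S$. Multiplying by $\varphi$ and integrating gives $c_j\int\varphi=nj\Area(\hat S)$.
\end{proof}

The next identity is the equation for the height function. It contains no error term that is linear in $\nabla t$.

\begin{lemma}\label{L:height}
Let $\Si$ be a closed hypersurface in the foliated region which is minimal for $e^{2sf}g$. Then for every Lipschitz function $\theta$ on $\Si$,
\begin{equation}\label{E:height}
\int_\Si e^{nsf}\Big(\varphi^2\langle\nabla\theta,\nabla t\rangle+\theta\,(F+\mathcal E)\Big)=0,
\end{equation}
where all quantities are computed with $g$, and
\[ F=\varphi H(t)+ns\,\partial_tf,\qquad |\mathcal E|\leq C_0|\nabla t|^2,\qquad C_0=\sup\big(|\varphi\,\partial_t\varphi|+\varphi^2|\partial_tg_t|\big). \]
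\end{lemma}

\begin{proof}
The first variation of $\int_\Si e^{nsf}$ along $\theta\partial_t$ vanishes. The tangential part of $\partial_t$ is $\varphi^2\nabla t$, so it remains to compute $\Div_\Si\partial_t$. Let $N$ be a local unit normal of $\Si$, and $N'$ its component tangent to the leaves. Then $|N'|^2=\varphi^2|\nabla t|^2$, and
\[ \Div_\Si\partial_t=\tfrac12\tr_\Si(\partial_tg)=\varphi\,\partial_t\varphi\,|\nabla t|^2+\varphi H(t)-\tfrac12\partial_tg_t(N',N').\qedhere \]
\end{proof}

\section{Limits of min-max hypersurfaces from bumpy metrics}\label{S:limits}

Bumpy metrics are $C^\infty$-dense \cite{White91,White17}, and $\om_k(M,g)$ is continuous in $g$ \cite{IMN}. We use the following two results.

\begin{theorem}[Zhou \cite{Zhou}, Marques-Neves \cite{MN21}]\label{T:bumpy}
If $g$ is bumpy and $k\in\N$, there is a closed, embedded, two-sided minimal hypersurface with area $\om_k(M,g)$ and index $k$.
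\end{theorem}

\begin{theorem}[Sharp \cite{Sharp}]\label{T:Sharp}
Let $g_j\to g$ smoothly, and let $\Si_j$ be closed, embedded, $g_j$-minimal hypersurfaces with bounded area and index at most $k$. Then a subsequence converges as varifolds to $\sum_i m_i[S_i]$, where the $S_i$ are disjoint, connected, closed, embedded, $g$-minimal, and $\sum_i\ind(S_i)\leq k$. If $m_i=1$, the convergence is smooth near $S_i$. If $m_i\geq2$, then $S_i$ is degenerate stable.
\end{theorem}

This is \cite[Theorems 2.3 and A.6]{Sharp}. The positive Jacobi field on $\hat S_i$ is the limit of the normalized distance between the outermost sheets; see also \cite[Section 4, Parts 4, 5 and 8]{Zhou}.

\begin{definition}
Let $\cR_k(g)$ be the set of varifold limits of hypersurfaces as in Theorem \ref{T:bumpy}, taken along sequences of bumpy metrics converging smoothly to $g$.
\end{definition}

\begin{lemma}\label{L:limits}
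The set $\cR_k(g)$ is nonempty, and it has the following properties.
\begin{enumerate}[label=(\roman*)]
\item Each $V\in\cR_k(g)$ satisfies \eqref{E:realization}. Any component of $V$ which is one-sided or has multiplicity at least two is degenerate stable.
\item If $V\in\cR_k(g)$ has multiplicity one, then its support is two-sided and satisfies \eqref{E:mult one}.
\item If $g_j\to g$ smoothly and $V_j\in\cR_k(g_j)$, then a subsequence converges to some $V\in\cR_k(g)$, and the supports converge in the Hausdorff distance.
\end{enumerate}
\end{lemma}

\begin{proof}
Nonemptiness, (i) and (ii) follow from the two theorems. Indeed, near a component of multiplicity one the convergence is smooth, so that component is two-sided and the Jacobi eigenvalues converge. Property (iii) follows from a diagonal argument and the monotonicity formula.
\end{proof}

\section{Min-max hypersurfaces have multiplicity one away from exceptional components}\label{S:main}

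\subsection{Choice of the perturbation}
Let $S$ be degenerate stable and not exceptional. Then $t=0$ is an isolated zero of $H$. After possibly reversing $t$, one of the following holds for small $t\neq0$, and we choose a function $\psi$ accordingly.
\begin{itemize}
\item {\em Type I:} $H(t)>0$. We put $\psi(t)=t$.
\item {\em Type II:} $tH(t)>0$. We put $\psi(t)=t^2$.
\item {\em Type III:} $tH(t)<0$, and $S$ has order $q<n$. We put $\psi(t)=-t^2$.
\end{itemize}
If $S$ is one-sided then $H$ is odd, so Type I does not occur. We say that $f\in C^\infty(M)$ is {\em adapted} to $S$ if, in some neighborhood of $S$,
\[ f(x,t)=\eta(x)\psi(t),\qquad \eta\geq0,\quad \eta\not\equiv0. \]

\begin{lemma}[Key Lemma]\label{L:key}
Let $f$ be adapted to $S$, and put $g^s=e^{2sf}g$. Given $\La>0$ and $k\in\N$, there is $\de>0$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item Let $0\leq s<\de$, and let $\Si\subset\{|t|<\de\}$ be a nonempty, closed, embedded, $g^s$-minimal hypersurface with area at most $\La$ and index at most $k$. Then $\Si=S$.
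\item If $0<s<\de$ and $S$ is $g^s$-minimal, then $S$ is not degenerate stable for $g^s$.
\end{enumerate}
\end{lemma}

\begin{proof}
We take $\de$ so small that $C_0|t|\leq\varphi^2/2$ on $\{|t|<\de\}$. In \eqref{E:height} we now have
\[ F=\varphi H(t)+ns\,\eta(x)\psi'(t). \]

\medskip
\noindent{\bf Part 1}: {\em Types I and II, and statement (ii).}
In Type I we have $F\geq0$. Take $\theta=e^{Kt}$ in \eqref{E:height}, where $K\varphi^2>C_0$. Then $\nabla t=0$ and $F=0$ on $\Si$. So each component of $\Si$ is a leaf on which $F$ vanishes, which forces $\Si=S$ and $s=0$. In Type II we have $tF>0$ for $t\neq0$, and $\theta=t$ gives $t=0$ on $\Si$.

Statement (ii) is thus vacuous in Type I. In Types II and III the hypersurface $S$ remains minimal, and its Jacobi operator becomes $L+2ns\eta/\varphi^2$ and $L-2ns\eta/\varphi^2$ respectively. Since $L\geq0$ has kernel spanned by $\varphi_0>0$, the first eigenvalue becomes positive in the first case and negative in the second.

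\medskip
\noindent{\bf Part 2}: {\em Integral estimates in Type III.}
Suppose (i) fails for all $\de$. Then there are $s_j\to0$ and $g^{s_j}$-minimal hypersurfaces $\Si_j$ with area at most $\La$, index at most $k$, and
\[ 0<d_j:=\max_{\Si_j}|t|\to0. \]
We pass to subsequences freely and drop the index $j$ from $\Si_j,s_j,d_j$. Constants are independent of $j$. The force $F$ has the sign of $-t$, and
\begin{equation}\label{E:force}
c\big(|t|^{q-1}+s\eta|t|\big)\leq|F|\leq C\big(|t|^{q-1}+s\eta|t|\big).
\end{equation}
Put $F_*=d^{q-1}+sd$, so that $|F|\leq CF_*$ on $\Si$. Taking $\theta=t$ in \eqref{E:height} gives
\begin{equation}\label{E:tilt}
E:=\int_\Si|\nabla t|^2\leq CdF_*=o(d^2).
\end{equation}
Taking $\theta=t|t|^{p-2}$ with $p\geq2$, and using $|F|\leq C|t|$, gives
\[ \int_\Si\big|\nabla|t|^{p/2}\big|^2\leq Cp\int_\Si|t|^p. \]
The $g$-mean curvature of $\Si$ is bounded, so the Sobolev inequality of Michael-Simon \cite{MS} holds on $\Si$ with a uniform constant. Moser iteration then yields
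\begin{equation}\label{E:Moser}
d^2\leq C_1\int_\Si t^2.
\end{equation}
By the monotonicity formula, the part of $\Si$ which projects into a ball of radius $r\geq d$ in $\hat S$ has area at most $Cr^n$.

\medskip
\noindent{\bf Part 3}: {\em The hypersurface is graphical away from finitely many balls of radius comparable to $d$.}
Let $\rho=Rd$, where $R$ is a large constant. Choose in $M$ a maximal disjoint family of balls of radius $\rho$ in each of which $\Si$ is unstable. There are at most $k$ of them. If $y\in\Si$ lies outside the concentric balls of radius $2\rho$, then $\Si$ is stable in $B_\rho(y)$. The curvature estimate of Schoen-Simon \cite{SS} gives $|A|\leq C/\rho$ on $\Si\cap B_{\rho/2}(y)$, with $C$ independent of $R$.

We claim that $\varphi|\nabla t|(y)\leq1/10$ if $R$ is large. Otherwise, follow the geodesic of $\Si$ that leaves $y$ in the direction $\nabla t$. The second derivative of $t$ along it is at most $C/\rho$, so $t$ increases by at least $c\rho$. This is impossible once $cR>2$. We fix such an $R$.

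We obtain sets $Y_j\subset\hat S$ of at most $2k$ points and a constant $R'$ such that, over
\[ G_j=\{x\in\hat S:\dist(x,Y_j)>R'd\}, \]
the hypersurface $\Si$ is locally a finite union of disjoint graphs of bounded slope. The points which are highest in their fiber form a set $\Si^{\rm top}$ that is open and closed in $\Si\cap\pi^{-1}(G_j)$. Define
\[ \zeta=\min\Big\{1,\Big(\frac{\dist(\pi(\cdot),Y_j)}{R'd}-2\Big)^+\Big\}\ \text{ on }\Si^{\rm top},\qquad \zeta=0\ \text{ elsewhere}. \]
If $Y_j$ is empty, we take $\zeta=1$ on $\Si^{\rm top}$. Then $\zeta$ is Lipschitz on $\Si$, and the area bound in Part 2 gives
\begin{equation}\label{E:capacity}
\int_\Si|\nabla\zeta|^2\leq Cd^{n-2}.
\end{equation}

\medskip
\noindent{\bf Part 4}: {\em The force on an outermost sheet.}
Let $Y$ be the limit of the finite sets $Y_j$. For small $r>0$, let $K$ be $\hat S$ with the open $r$-balls about $Y$ removed. Then $K$ is a connected smooth domain, and $\int_K\eta\geq\frac12\int_{\hat S}\eta$. For large $j$, the part of $\Si$ over $K$ consists of graphs $t=u^i(x)$ with $u^1<\dots<u^\mu$, and $\mu$ is bounded in terms of $\La$. By \eqref{E:tilt} and the Poincar\'e inequality, $u^i/d$ converges in $L^2(K)$ to a constant $b_i$.

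The rest of $\Si$ has area at most $Cr^n$. So if $r$ is small, \eqref{E:Moser} shows that $\mu\geq1$ and $\max_i|b_i|\geq b>0$, where $b$ is independent of $r$. After possibly reversing $t$ before defining $\zeta$, we may assume $b_\mu\geq b$. Then $u^\mu\geq bd/2$ on $K$ outside a set whose measure tends to zero. By \eqref{E:force},
\[ \int_\Si e^{nsf}\zeta\,(-F)\geq\big(c-Cr^n-o(1)\big)F_*, \]
with $c>0$ independent of $r$. Fix $r$ with $Cr^n<c/2$.

On the other hand, take $\theta=\zeta$ in \eqref{E:height}. By \eqref{E:tilt} and \eqref{E:capacity},
\[ \int_\Si e^{nsf}\zeta\,(-F)\leq C\|\nabla\zeta\|_{L^2}E^{1/2}+CE\leq C\big(d^{n-1}F_*\big)^{1/2}+CdF_*. \]
The last two displays give $d^{q-1}\leq F_*\leq Cd^{n-1}$. This contradicts $q<n$ and $d\to0$.
\end{proof}

\subsection{Proof of Theorem A}
A degenerate stable hypersurface that is not exceptional is isolated among minimal embeddings, because nearby minimal graphs are leaves. Hence there are at most countably many, say $S_1,S_2,\dots$. We apply Lemma \ref{L:key} with $\La=\om_k(M,g)+1$.

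\medskip
\noindent{\bf Step 1}: {\em For each $J$ there is $V^J\in\cR_k(g)$ in which each of $S_1,\dots,S_J$ has multiplicity at most one.}

By unique continuation, each $S_i$ with $i\leq J$ contains a point which lies on none of the others. Choose small disjoint balls $B_i$ about these points, so that $\overline B_i$ misses the other hypersurfaces. Choose $f_i$ supported in $B_i$ and adapted to $S_i$. Then $f=f_1+\dots+f_J$ is adapted to all of $S_1,\dots,S_J$.

Take $s_j\to0$ with $s_j>0$, and $V_j\in\cR_k(e^{2s_jf}g)$. By Lemma \ref{L:limits}(iii) we may assume $V_j\to V^J\in\cR_k(g)$. Suppose that $S_i$, $i\leq J$, is a component of $V^J$. For large $j$, the part of $\spt V_j$ near $S_i$ is a nonempty closed minimal hypersurface to which Lemma \ref{L:key}(i) applies, so it equals $S_i$. By Lemma \ref{L:key}(ii) and Lemma \ref{L:limits}(i), $S_i$ is two-sided and has multiplicity one in $V_j$. Hence it has multiplicity one in $V^J$. Note that we have also shown that $S_i$ is two-sided whenever it occurs in $V^J$.

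\medskip
\noindent{\bf Step 2}: {\em Passage to the limit.}

If the list of the $S_i$ is finite, let $V=V^J$ for the last $J$; if it is empty, let $V$ be any element of $\cR_k(g)$. Otherwise let $V\in\cR_k(g)$ be a subsequential limit of $V^J$ as $J\to\infty$. If $S_i$ is a component of $V$, then Lemma \ref{L:key}(i) with $s=0$ shows that $\spt V^J$ coincides with $S_i$ near $S_i$ for large $J$ in the subsequence. By Step 1, $S_i$ is two-sided and has multiplicity one in $V$.

Any other component of $V$ is either exceptional or not degenerate stable. In the latter case it is two-sided with multiplicity one, by Lemma \ref{L:limits}(i). This proves the first statement of Theorem A, and the second follows from Lemma \ref{L:limits}(ii). \qed

\section{Application to families of metrics}\label{S:families}

\begin{proof}[Proof of Theorem B]
Put $q=q_n$. For a family $\ga$ and $\La\in\N$, let $\cZ_\La(\ga)$ be the set of pairs $(\tau,S)$ such that $S$ is degenerate stable of order at least $q$ for $\ga(\tau)$, and $\Area(\hat S)\leq\La$. Let $\cZ'_\La(\ga)$ be the subset where $S$ is one-sided. By Theorem A and the Baire category theorem, it suffices to show that the condition $\cZ_\La(\ga)=\emptyset$ is open and dense.

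\medskip
\noindent{\bf Step 1}: {\em Compactness.}
Let $\ga_j\to\ga$ and $(\tau_j,S_j)\in\cZ_\La(\ga_j)$. By the curvature estimate \cite{SS}, along a subsequence $\tau_j\to\tau$ and $S_j$ converges smoothly, possibly with multiplicity, to a connected minimal hypersurface $S$. Since $S_j$ is connected and embedded, it is either a single graph over $S$, or $S$ is one-sided and $S_j$ is a two-sided graph over $\hat S$.

In both cases $\hat S_j\to\hat S$ smoothly. So $S$ is degenerate stable, and $\hat S_j$ is a leaf of the foliation near $\hat S$ for $\ga_j(\tau_j)$. The vanishing of $H,H',\dots,H^{(q-2)}$ passes to the limit, so $(\tau,S)\in\cZ_\La(\ga)$. If the $S_j$ are one-sided, so is $S$. Therefore both $\cZ_\La=\emptyset$ and $\cZ'_\La=\emptyset$ are open conditions.

\medskip
\noindent{\bf Step 2}: {\em Removing one-sided hypersurfaces.}
In case (a) every closed embedded hypersurface separates, and there is nothing to prove. Consider case (b). Near a point $(\tau_0,S)\in\cZ'_\La(\ga)$, any one-sided minimal graph lifts to the invariant leaf $t=0$. If it has order at least $q$, then
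\begin{equation}\label{E:one-sided equations}
H'(0)=H'''(0)=\dots=H^{(q-3)}(0)=0.
\end{equation}
These are $(q-2)/2$ equations. By Lemma \ref{L:variation}, conformal factors equal to $t^2,t^4,\dots,t^{q-2}$ near $S$ change their left hand sides by an invertible triangular matrix.

By Step 1 there are a finite-dimensional space $W\subset C^\infty(M)$ and finitely many such neighborhoods with two properties. First, in each neighborhood the left hand side of \eqref{E:one-sided equations} for the metric $e^{2w}\ga(\tau)$ is a submersion in $w\in W$, for small $w$. Second, these neighborhoods contain $\cZ'_\La(e^{2w}\ga)$ for all small $w$. The solutions $(w,\tau)$ form manifolds of dimension $\dim W+p-(q-2)/2<\dim W$, whose projections to $W$ have measure zero. So $\cZ'_\La(e^{2w}\ga)=\emptyset$ for some arbitrarily small $w$.

\medskip
\noindent{\bf Step 3}: {\em Removing two-sided hypersurfaces.}
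We may now assume that $\cZ'_\La$ is empty for $\ga$ and for all nearby families. Near a point $(\tau_0,S)\in\cZ_\La(\ga)$, the elements of $\cZ_\La$ are leaves, and they solve the $q-1$ equations
\[ H(t)=H'(t)=\dots=H^{(q-2)}(t)=0 \]
in the $p+1$ unknowns $(\tau,t)$. By Lemma \ref{L:variation}, conformal factors equal to $t,t^2,\dots,t^{q-1}$ near $S$ make these equations a submersion. In both cases (a) and (b) we have $p+1<q-1$, so the argument of Step 2 applies.

Finally, suppose the values on $\partial P$ are prescribed and bumpy. Then no point of $\cZ_\La$ lies over $\partial P$. We repeat the proof with $e^{2\chi(\tau)w}\ga(\tau)$, where $\chi$ vanishes on $\partial P$ and is positive elsewhere.
\end{proof}

\section{Families in which higher multiplicity cannot be avoided}\label{S:examples}

We first bound the tilt of a connected minimal hypersurface from below, in the spirit of the height estimates of Allard and Almgren. No index bound is needed.

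\begin{lemma}\label{L:tilt lower bound}
Given $\La,D>0$ and $q\geq\max\{4,n\}$, there is $c_0>0$ with the following property. Let $\Si^n$ be a connected closed minimal hypersurface of area at most $\La$. Assume that, within distance one of $\Si$, the ambient sectional curvatures lie in $[-2,2]$ and the injectivity radius is at least one. Let $w:\Si\to\R$ be $2$-Lipschitz for the ambient distance, with $\max w-\min w\geq d/2$ for some $0<d\leq D$. Then
\[ \int_\Si|\nabla w|^2\geq c_0d^q. \]
\end{lemma}

\begin{proof}
By Hoffman-Spruck \cite{HS}, there are $v_0,C>0$ depending only on $n$ such that $\|u\|_{L^{n/(n-1)}}\leq C\|\nabla u\|_{L^1}$ for every Lipschitz function $u$ whose support has area at most $v_0$.

Fix an integer $J>\La/v_0$, and choose $J$ disjoint closed intervals of length $d/(4J)$ in the range of $w$. The preimage of one of them has area less than $v_0$. Let $u$ be the composition of $w$ with the tent function of height one on that interval, and put $E=\int_\Si|\nabla w|^2$. Then $\int|\nabla u|^2\leq CE/d^2$.

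Since $\Si$ is connected, $u=1$ at some point. So $u\geq1/2$ on the part of $\Si$ in an ambient ball of radius $cd$. By the monotonicity formula this part has area at least $cd^n$. If $n\geq3$, the Sobolev inequality gives
\[ cd^{n-2}\leq\|u\|^2_{L^{2n/(n-2)}}\leq C\|\nabla u\|_{L^2}^2\leq CE/d^2. \]
If $n=2$, it gives $cd^2\leq\|u\|_{L^2}^2\leq C\|\nabla u\|_{L^2}^2\leq CE/d^2$. Thus $E\geq cd^n$ or $E\geq cd^4$ respectively, and the lemma follows because $d\leq D$.
\end{proof}

\begin{proof}[Proof of Theorem C]
Put $\La=2(m+1)\sigma_n$.

\medskip
\noindent{\bf Step 1}: {\em The central metric.}
By the monotonicity formula there is $D>2$ with the following property. In any metric sufficiently close to the product metric on $\mS^n\times[-D-2,D+2]$, a connected minimal hypersurface of area at most $\La$ which meets $\{|t|\leq1\}$ cannot reach $\{|t|=D\}$. Let $c_0$ be given by Lemma \ref{L:tilt lower bound}. Let $\ell$ be given by Lemma \ref{L:cylinder} with $\ep=1/(8m)$, and put $T=D+m(\ell+1)+3$.

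For small $\kappa>0$, consider on $\mS^{n+1}$ the smooth metric
\[ g=dt^2+\rho(t)^2g_{\mS^n},\qquad \rho(t)=1-\kappa t^q\ \text{ for }|t|\leq T, \]
where $\rho$ is even, $\rho'<0$ for $t>0$, and the metric closes up smoothly at two poles. It is invariant under the antipodal map $(x,t)\mapsto(-x,-t)$. The level sets of $t$ have constant mean curvature $H=n\rho'/\rho$, so
\[ tH(t)<0\ \text{ for }t\neq0,\qquad |H(t)|\leq C\kappa|t|^{q-1}\ \text{ for }|t|\leq T. \]
The equator $S=\{t=0\}$ is degenerate stable of order $q$. From now on $C$ denotes constants independent of $\kappa$.

The level sets of $t$ have area at most $\sigma_n$. Taking unions of $m$ of them gives $\om_m\leq m\sigma_n$; see \cite[Section 5]{MN17}. The same bound holds on $\RP^{n+1}$, using the level sets of $|t|$. For a lower bound, choose $m$ disjoint cylinders $R_i$ of length $\ell$ in $\{0<t<T\}$. The Lusternik-Schnirelmann inequality \cite{Guth,LMN} gives $\om_m\geq\sum_i\om_1(R_i)$. Every $1$-sweepout of $R_i$ has a slice that bisects the volume, so Lemma \ref{L:cylinder} applies. For small $\kappa$ we obtain, both on $\mS^{n+1}$ and on $\RP^{n+1}$,
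\begin{equation}\label{E:width range}
(m-\tfrac14)\sigma_n\leq\om_m(g)\leq m\sigma_n.
\end{equation}
We fix $\kappa$ so that, in addition, $\kappa$ is small relative to $c_0$ as required in Step 3.

\medskip
\noindent{\bf Step 2}: {\em The families.}
Let $\beta$ be an even cutoff function of $t$, equal to one near $0$. In case (a) put
\[ \ga(\tau)=\exp\Big(2\beta\sum_{j=1}^{q-2}\tau_jt^j\Big)g, \]
for $\tau$ in a small closed ball. Consider the map from a neighborhood of $0\in\R^{q-1}$ to $\R^{q-1}$ given by
\[ (\tau,t)\mapsto\big(H_{\ga(\tau)}(t),H'_{\ga(\tau)}(t),\dots,H^{(q-2)}_{\ga(\tau)}(t)\big). \]
It vanishes at the origin. Its differential there is triangular and invertible, by Lemma \ref{L:variation} and $H^{(q-1)}(0)\neq0$. So for every family $\ga'$ close to $\ga$, the corresponding map has a zero $(\tau',t_0)$ near the origin. Put $g'=\ga'(\tau')$, and let $S'$ be the leaf with parameter $t_0$.

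In case (b) we use only the even powers $t^2,\dots,t^{q-2}$, and we solve \eqref{E:one-sided equations} in the same way. We lift the resulting metric to an invariant metric $g'$ on $\mS^{n+1}$, and let $S'$ be the invariant leaf.

In both cases $g'\to g$ and $S'\to S$ smoothly as $\ga'\to\ga$. Let $t'$ be the parameter of the constant mean curvature foliation of $g'$, normalized to vanish on $S'$, and let $\tilde H(t')$ be the mean curvature of its leaves. There is $\de\in(0,1/2)$, independent of $\ga'$, such that $t'$ is defined and smoothly close to $t$ on $\{|t|\leq2\de\}$. Since $\tilde H$ vanishes to order $q-1$ at $0$ and $\tilde H^{(q-1)}$ is close to $H^{(q-1)}$, we can choose $\de$ so that in this region
\begin{equation}\label{E:perturbed force}
t'\tilde H(t')<0\ \text{ for }t'\neq0,\qquad |\tilde H(t')|\leq C\kappa|t'|^{q-1}.
\end{equation}
In particular $S'$ is a local maximum of order $q$.

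\medskip
\noindent{\bf Step 3}: {\em If $\ga'$ is close to $\ga$, then $S'$ is the only connected, closed, embedded, $g'$-minimal hypersurface of area at most $\La$.}

Let $\Si$ be such a hypersurface. It cannot lie in a small convex ball about a pole. Outside these balls, the level sets of $t$ with $|t|\geq\de/2$ have $g'$-mean curvature vector pointing strictly away from $S$. By the maximum principle, $\Si$ meets $\{|t|\leq\de/2\}$. Hence $d:=\max_\Si|t|\leq D$.

Suppose that $d\geq\de$. Then $t$ oscillates by at least $d/2$ on $\Si$. Apply the first variation formula to $t\partial_t$. For the metric $g$, the proof of Lemma \ref{L:height} shows that the divergence of this field along any hypersurface is $(1+O(\kappa))|\nabla t|^2+tH(t)$. For $g'$ it differs from this by a quantity that tends to zero uniformly as $g'\to g$. Together with Lemma \ref{L:tilt lower bound}, we get
\[ c_0d^q\leq\int_\Si|\nabla t|^2\leq C\kappa d^q+o(1). \]
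This is impossible if $C\kappa<c_0/2$ and $g'$ is close to $g$.

So $\Si\subset\{|t|<\de\}$. By \eqref{E:perturbed force} and the maximum principle, $\Si$ meets $S'$. Put $d'=\max_\Si|t'|$, and suppose $d'>0$. Apply Lemma \ref{L:height} to the metric $g'$, with $s=0$ and $\theta=t'$. By \eqref{E:perturbed force} and Lemma \ref{L:tilt lower bound},
\[ c_0(d')^q\leq\int_\Si|\nabla t'|^2\leq C\kappa(d')^q, \]
which is again impossible. Hence $\Si=S'$.

\medskip
\noindent{\bf Step 4}: {\em The multiplicity.}
By \eqref{E:width range} and the continuity of $\om_m$, we have $|\om_m(g')-m\sigma_n|<\sigma_n/3$ when $\ga'$ is close to $\ga$.

In case (a), Step 3 and \eqref{E:realization} show that $\om_m(g')$ is an integer multiple of $\Area(S')$. Since $\Area(S')$ is close to $\sigma_n$, this integer is $m$.

In case (b), a connected minimal hypersurface in $\RP^{n+1}$ of area at most $(m+1)\sigma_n$ lifts to one of area at most $\La$. By Step 3 it is the one-sided quotient of $S'$, whose area is close to $\sigma_n/2$. So $\om_m(g')$ is $2m$ times this area.
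\end{proof}

\appendix
\section{Bisecting a long cylinder}

\begin{lemma}\label{L:cylinder}
For every $\ep\in(0,1/2)$ there is $\ell>0$ such that every set $\Omega\subset\mS^n\times(0,\ell)$ of half the volume has relative perimeter at least $(1-\ep)\sigma_n$.
\end{lemma}

\begin{proof}
We may assume that the perimeter is at most $\sigma_n$. Let $\alpha(t)$ be the fraction of $\mS^n\times\{t\}$ occupied by $\Omega$. The isoperimetric inequality on $\mS^n$ and slicing give
\[ \int_0^\ell\min\{\alpha,1-\alpha\}\,dt\leq C(n). \]
So the set where $\ep/2<\alpha<1-\ep/2$ has measure at most $2C(n)/\ep$. Since $\int_0^\ell\alpha=\ell/2$, for large $\ell$ both $\{\alpha\leq\ep/2\}$ and $\{\alpha\geq1-\ep/2\}$ have positive measure. The perimeter bounds the $L^1$ distance between almost any two slices, and so it is at least $(1-\ep)\sigma_n$.
\end{proof}

\end{document}
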